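\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\bA{\mathbb{A}}
\newcommand\bM{\mathbb{M}}
\newcommand\cD{\mathcal{D}}
\newcommand\cU{\mathcal{U}}
\newcommand\cW{\mathcal{W}}
\newcommand\sT{\mathsf{T}}
\newcommand\sR{\mathsf{R}}
\newcommand\sQ{\mathsf{Q}}
\newcommand\eps{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\begin{document}

\title[Sobolev space theory of integro-differential equations]
{On the Sobolev space theory of elliptic integro-differential equations:
failure of the Alexandrov estimate and sharp conditions for existence and
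uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $W^2_p$-theory of fully nonlinear elliptic equations with VMO
coefficients does not extend to equations of order $\sigma\in(0,2)$ whose
kernels are comparable to that of the fractional Laplacian. The Alexandrov
estimate is false, even in qualitative form. For the nonlocal Pucci equation
both existence and uniqueness fail in every $H^\sigma_p$. For linear equations
whose coefficients have modulus of continuity $\omega$, the $L_p$-theory and
the Alexandrov estimate hold if and only if
$\int_0^1\omega^2(r)\,dr/r<\infty$. Viscosity solutions and solutions of the
martingale problem are unique if $\omega(r)=o(|\ln r|^{-1/2})$ and need not be
unique if $\omega(r)=O(|\ln r|^{-1/2})$. In particular, the Stroock--Varadhan
theorem is false for stable-like processes. The results hold in every
dimension, for every order, and for every ellipticity ratio greater than one.
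\end{abstract}

\maketitle

\section{Introduction}

Two facts underlie the Sobolev space theory of uniformly elliptic equations
$H(u,Du,D^2u,x)=0$. One is the Evans--Krylov theorem. The other is the
Alexandrov estimate, which bounds a solution by an $L_p$-norm of the free term
regardless of the regularity of the coefficients. From them Caffarelli
\cite{Ca89} derived interior $W^2_p$-estimates, and Dong, Krylov, and Li
\cite{DKL} derived solvability for equations with VMO coefficients. Krylov
\cite{Kr13} then proved existence and uniqueness in $W^2_p$, $p>d$, assuming
only that, for large $D^2u$, the main part of $H$ is close in the mean to a
convex function. His theorem contains the linear theory of \cite{CFL} for such
$p$. The probabilistic side of the linear theory is the theorem of Stroock and
Varadhan \cite{SV}: a nondegenerate diffusion with continuous coefficients is
determined by its generator.

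We investigate what remains of these statements if diffusions are replaced
with jump processes, that is, for equations built from the operators
\begin{equation}\label{1.1}
L_au(x)=c\int_{\bR^d}\big(u(x+y)+u(x-y)-2u(x)\big)
\frac{a(x,y)}{|y|^{d+\sigma}}\,dy,
\end{equation}
where $\sigma\in(0,2)$ and $a$ lies between two positive constants. In H\"older
spaces the analogy with second-order equations is very close. There is a
Krylov--Safonov theorem \cite{BL,CS09}, and there are Evans--Krylov and
Schauder theorems for convex equations \cite{CS11,Se}.

In Sobolev spaces the picture has been far less complete. The substitute for
the Alexandrov estimate found in \cite{CS09} involves maxima of the free term
over cubes. Guillen and Schwab \cite{GS} obtained an integral estimate when $a$
is a quadratic form in $y/|y|$, and for such kernels Kitano \cite{Ki} proved an
analogue of Caffarelli's theorem. For the class \eqref{1.1} even the following
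question was left open (cf.\ \cite{GS}): if $L_au\ge-I_A$ in a ball and
$u\le0$ outside, must $\sup u$ be small when the measure of $A$ is small?

As for linear equations, the $L_p$-theory is known for $a$ independent of $x$
\cite{DK} and for $a$ H\"older continuous in $x$ \cite{MP14,DJK}; see also the
survey \cite{Do}. Continuity in $x$ is enough if $a$ is smooth and homogeneous
of degree zero in $y$ \cite{MP92}. Without homogeneity, Bass and Tang \cite{BT}
proved uniqueness for the martingale problem under a continuity assumption on
$a(x,y)(1+\ln^+(1/|y|))^{1+\eta}$, $\eta>0$. As far as we know, it has not been
decided whether continuity of $a$ itself suffices.

The answers turn out to be negative, and we find the exact points at which the
theory breaks down. The analogue of the theorem in \cite{Kr13} is false for the
simplest convex equation with constant coefficients (Theorem \ref{thm1}). The
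modulus of continuity of $a$ in $x$ guarantees the $L_p$-theory and the
Alexandrov estimate exactly when it satisfies the square Dini condition
(Theorems \ref{thm2} and \ref{thm3}). Uniqueness survives slightly longer and is
lost at the modulus $|\ln r|^{-1/2}$ (Theorem \ref{thm4}). Nadirashvili's
example of nonuniqueness for diffusions \cite{Na} needs discontinuous
coefficients and $d\ge3$. Ours has uniformly continuous coefficients,
arbitrarily close to a constant, and exists already on the line.

The reason for the difference is that $a(x,y)$ can be chosen independently on
different scales of $|y|$. By slowing down the jumps of size $q^{-k}$ where
$\cos(q^kx_1)>0$, we give the $k$th ``digit'' of the position of the process a
bias $\eps_k$. If $\sum\eps_k^2=\infty$, the invariant measures become singular,
like Riesz products. If, moreover, the bias in each block of digits follows the
majority in the next, finer block, then a sign chosen at infinitely small scales
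is felt at scale one.

Several of these ideas come from other subjects. Riesz products and the square
Dini condition appear in the study of elliptic measure \cite{CFK,FJK}. Coifman
and Meyer \cite{CM} showed that the same condition governs the
$L_p$-boundedness of pseudodifferential operators. The decomposition in Section
\ref{sec7} and the lacunary test functions in Section \ref{sec5} are adapted
from that theory. The majority rule was introduced by Bramson and Kalikow
\cite{BK} to show nonuniqueness of $g$-measures, for which thresholds similar to
ours were found in \cite{JO,JOP,BHS}. The iteration in Section \ref{sec3} is a
form of convex integration; compare \cite{AFS}.

\section{Main results}\label{sec2}

Fix $d\ge1$, $\sigma\in(0,2)$, and $\theta\in(0,1)$. Set
$$
\delta_yu(x)=u(x+y)+u(x-y)-2u(x),\qquad K(y)=c|y|^{-d-\sigma},
$$
where $c$ is such that
$$
\nu(dy)=2(1-\cos y_1)K(y)\,dy
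$$
is a probability measure. For bounded Borel $a$ define $L_a$ by \eqref{1.1}
with this $c$. Then $L_1=-(-\Delta)^{\sigma/2}$. By $H^\sigma_p$,
$p\in(1,\infty)$, we mean the space of $u\in L_p=L_p(\bR^d)$ such that
$L_1u\in L_p$. The open ball of radius $r$ centered at the origin is denoted by
$B_r$.

Let $\bA_\theta$ be the set of Borel functions $a(x,y)$ that are even in $y$ and
satisfy $|a-1|\le\theta$. Up to a constant factor, every operator \eqref{1.1}
corresponds to an element of some $\bA_\theta$. Put
$$
\omega_a(r)=\sup\{|a(x,y)-a(z,y)|:|x-z|\le r,\ y\in\bR^d\}.
$$
The Pucci operator of \cite{CS09} is
$$
P[u]=\sup_{a\in\bA_\theta}L_au=L_1u+\theta\cD u,\qquad
\cD u(x):=\int|\delta_yu(x)|K(y)\,dy.
$$
It is convex, positive homogeneous, and translation invariant. The expression
$L_1u+\theta\cD u$ defines $P[u]\in(-\infty,\infty]$ almost everywhere for any
$u\in H^\sigma_p$.

\begin{theorem}\label{thm1}
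(i) There is a function $f$, belonging to all $L_p$ with $p\in(1,\infty)$, such
that the equation $u-P[u]=f$ (a.e.) has no solution in any $H^\sigma_p$.

(ii) The equation $u-P[u]=0$ (a.e.) has a strictly positive continuous solution
which tends to zero at infinity and belongs to all $H^\sigma_p$,
$p\in(1,\infty)$.
\end{theorem}

By a \emph{modulus} we mean a continuous concave nondecreasing function
$\omega:[0,\infty)\to[0,2]$ with $\omega(0)=0$. The square Dini condition is
\begin{equation}\label{dini}
\int_0^1\frac{\omega^2(r)}{r}\,dr<\infty .
\end{equation}
Following the pattern of \cite{Kr13}, in the positive result we consider the sum
of a main part and a subordinate part. The latter need not be convex and may
depend on $x$ in a merely measurable way.

\begin{assumption}\label{as1}
We have $H[u]=L_au+G[u]$, where $a\in\bA_\theta$, $\omega_a\le\omega$, and $G$
maps $H^\sigma_p$ into measurable functions in such a way that $G[0]=0$ and
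$$
|G[u]-G[v]|\le\cD_\omega(u-v),\qquad
\cD_\omega u(x):=\int\omega(|y|)|\delta_yu(x)|K(y)\,dy .
$$
\end{assumption}

\begin{theorem}\label{thm2}
Let $p\in(1,\infty)$, and let Assumption \ref{as1} hold with a modulus $\omega$
satisfying \eqref{dini}. Then $L_a$ extends from the Schwartz space to a bounded
operator $H^\sigma_p\to L_p$, and there are $\lambda_0$ and $N$, depending only
on $d,\sigma,\theta,p$, and $\omega$, with the following properties.

(i) For any $\lambda\ge\lambda_0$ and $f\in L_p$ the equation
$\lambda u-H[u]=f$ has a unique solution $u\in H^\sigma_p$, and
$$
\lambda\|u\|_{L_p}+\|u\|_{H^\sigma_p}\le N\|f\|_{L_p}.
$$

(ii) If $p>d/\sigma$, $u\in C^2_b(\bR^d)$, and $u\le0$ outside $B_1$, then
$$
\sup u\le N\|(L_au)_-\|_{L_p(B_1)}.
$$
\end{theorem}

We call $a$ \emph{regular} if it is infinitely differentiable for $y\ne0$ and
$|y|^n|D^n_ya|$ is bounded for each $n$.

\begin{theorem}\label{thm3}
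Let $\omega$ be a modulus for which \eqref{dini} fails. Then there is a regular
$a\in\bA_\theta$ with $\omega_a\le\omega$ and $|a(x,y)-1|\le\omega(|y|)$ such
that the following holds.

(i) For every $p\in(1,\infty)$ the set $\{(u,L_au):u\in C_0^\infty\}$ is dense
in $H^\sigma_p\times L_p$. In particular, there are no $\lambda$ and $N$ for
which $\|u\|_{L_p}\le N\|\lambda u-L_au\|_{L_p}$ on $C_0^\infty$.

(ii) There are $u_n\in C_b^\infty(\bR^d)$ and open sets $A_n\subset B_1$ such
that
$$
L_au_n\ge-I_{A_n}\ \text{in }B_1,\quad u_n\le0\ \text{outside }B_1,\quad
|A_n|\to0,\quad\inf_n\sup_{B_1}u_n>0 .
$$
\end{theorem}

Our last result concerns generalized solutions. Let $a$ be continuous in $x$. A
bounded continuous $u$ is a \emph{viscosity solution} of $\lambda u-L_au=f$ if
$\lambda u-L_a\phi\le f$ at the points of global maximum of $u-\phi$, and
$\lambda u-L_a\phi\ge f$ at the points of global minimum, for every
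$\phi\in C^2$ growing not faster than $|x|^{\sigma/2}$. A solution of the
\emph{martingale problem} for $L_a$ is a law on the Skorokhod space under which
$\phi(X_t)-\int_0^tL_a\phi(X_s)\,ds$ is a martingale for every $\phi\in C^2_b$.

We use three standard facts (see Chapters 3 and 4 of \cite{EK}). The martingale
problem has a solution for every starting point. If $a^n\to a$ uniformly, then
solutions for $L_{a^n}$ starting at $x$ form a tight family whose limit points
are solutions for $L_a$. If the initial distribution of a solution always
determines its one-dimensional distributions, then it determines the solution.

\begin{theorem}\label{thm4}
(i) Let $a\in\bA_\theta$ and $\omega_a(r)=o(|\ln r|^{-1/2})$ as $r\downarrow0$.
Then for any $\lambda>0$ and bounded continuous $f$ the equation
$\lambda u-L_au=f$ has at most one viscosity solution. The martingale problem
for $L_a$ has a unique solution for every starting point.

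(ii) There are a regular $a\in\bA_\theta$ with $\omega_a(r)=O(|\ln r|^{-1/2})$
and a smooth periodic $f$ such that the equation $u-L_au=f$ has two periodic
H\"older continuous viscosity solutions $u^+$ and $u^-$ with $u^-<0<u^+$
everywhere. For every starting point the martingale problem for $L_a$ has at
least two solutions.
\end{theorem}

\begin{remark}
The coefficients in Theorems \ref{thm3} and \ref{thm4} (ii) are continuous in $x$
uniformly with respect to $(x,y)$, and $\theta$ may be as small as we like. Hence
neither a VMO condition, nor smallness of the oscillation, nor smoothness in $y$
can replace our assumptions. The functions $u^\pm$ are uniform limits of
classical solutions of equations whose coefficients are smooth and converge to
$a$ uniformly.
\end{remark}

\begin{remark}
The examples use the dependence of $a$ on $|y|$ in an essential way. They say
nothing about kernels that are homogeneous in $y$, such as those in
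\cite{GS,Ki}. We make no claim of uniformity as $\sigma\uparrow2$.
\end{remark}

\begin{example}
Let $\omega_a\le\omega$, and let countably many Borel functions
$a^{\alpha\beta}$ satisfy $|a^{\alpha\beta}(x,y)-a(x,y)|\le\omega(|y|)$. Then the
Isaacs operator $\inf_\beta\sup_\alpha L_{a^{\alpha\beta}}u$ satisfies Assumption
\ref{as1}. So does $H[u]=L_1u+\cD_\omega u$. For this last operator and large
$\lambda$, the equation $\lambda u-H[u]=f$ is solvable in $H^\sigma_p$ for all
$f\in L_p$ if and only if \eqref{dini} holds; see Lemma \ref{lem5.2}.
\end{example}

Below $N$ stands for constants whose values may differ from line to line. We
write $\la x\ra=(1+|x|^2)^{1/2}$ and denote the Hardy--Littlewood maximal operator
by $\bM$.

\section{Nonuniqueness for the simplest nonlinear equation}\label{sec3}

Set $\rho(x)=\la x\ra^{-d-\sigma}$. If $|g|+|D^2g|\le N\rho$, then
$\cD g\le N\rho$. To see this, use Taylor's formula for $|y|\le1$ and the
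inequality $\rho*\rho\le N\rho$ for $|y|>1$. In particular, for
$\rho_r(x)=\rho(x/r)$,
\begin{equation}\label{3.1}
\cD\rho_r\le N(d,\sigma)r^{-\sigma}\rho_r .
\end{equation}
We also need the identities
\begin{align}
\delta_y(ge)(x)&-g(x)\delta_ye(x)
=\sum_\pm e(x\pm y)\big(g(x\pm y)-g(x)\big)\notag\\
&=e(x)\delta_yg(x)+\sum_\pm\big(e(x\pm y)-e(x)\big)\big(g(x\pm y)-g(x)\big).
\label{3.2}
\end{align}

\begin{lemma}\label{lem3.1}
Let $g\in C_0^\infty$, $\xi\ge1$, and $e(x)=\cos(\xi x_1)$. Then
$$
\int|\delta_y(ge)-g\,\delta_ye|K(y)\,dy\le N\xi^{\sigma/2}\rho,
$$
where $N$ depends only on $d,\sigma$, and $g$.
\end{lemma}

\begin{proof}
We have $\cD g\le N\rho$ and
$|e(x+y)-e(x)|\le2\xi^{\sigma/2}\min(1,|y|^{\sigma/2})$. Since
$1+\sigma/2>\sigma$, also
$$
\int\min(1,|y|^{\sigma/2})|g(x+y)-g(x)|K(y)\,dy\le N\rho(x).
$$
It remains to apply \eqref{3.2}.
\end{proof}

Set $R[u]=u-P[u]$. By \eqref{3.1} we can fix $r$ so that $u_0:=\rho_r$ satisfies
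$R[u_0]\ge u_0/2$. For $u\in u_0+C_0^\infty$ the function $R[u]/\rho$ is bounded
and continuous. Let $\cU$ be the set of such $u$ for which $\inf R[u]/\rho>0$.

\begin{lemma}\label{lem3.2}
Let $u\in\cU$, $n\in\{1,2,\dots\}$, and $\tau=\theta/(16n)$. Then there is
$u'\in\cU$ such that
$$
|u'-u|\le2^{-n-1}u_0,\qquad\cD(u'-u)\le2\tau R[u],
$$
$$
\|R[u']\|_{L_p}\le(1-\theta\tau/4)\|R[u]\|_{L_p},\qquad p=1,\dots,n.
$$
\end{lemma}

\begin{proof}
Write $R=R[u]$. Take $g\in C_0^\infty$ with $0\le g\le R$, and set
$e=\cos(\xi x_1)$, $w=\tau\xi^{-\sigma}ge$, $u'=u+w$. By $o(\rho)$ we denote
functions whose ratio to $\rho$ tends to zero uniformly as $\xi\to\infty$. We
claim that
\begin{equation}\label{3.3}
\begin{gathered}
L_1w=-\tau ge+o(\rho),\qquad\cD w=\tau g|e|+o(\rho),\\
\cD u'=\cD u+\tau g|e|+o(\rho).
\end{gathered}
\end{equation}
By Lemma \ref{lem3.1}, in these three integrals $\delta_yw$ can be replaced with
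$$
B:=\tau\xi^{-\sigma}g\,\delta_ye=-2\tau\xi^{-\sigma}(1-\cos\xi y_1)\,ge.
$$
As $\nu$ has mass one, the first two relations follow. For the third one, put
$A=\delta_yu$ and observe that
$$
0\le|A|+|B|-|A+B|\le2\min(|A|,|B|)\le N\min(|y|^2,\xi^{-\sigma}g(x)).
$$
The integral of the right-hand side against $K$ vanishes off the support of $g$
and tends to zero uniformly. This proves \eqref{3.3}.

It follows that
$$
R[u']=R+\tau g(e-\theta|e|)+o(\rho)\ge R/2+o(\rho).
$$
Hence, for large $\xi$, we have $u'\in\cU$ and the first two inequalities of the
lemma hold.

Let $Z(t)=\cos t-\theta|\cos t|$ and $p\le n$. If we first let $\xi\to\infty$ and
then $g\uparrow R$, the ratio $\|R[u']\|^p_{L_p}/\|R\|^p_{L_p}$ tends to the mean
value of $(1+\tau Z)^p$ over a period. The mean value of $Z$ is $-2\theta/\pi$,
and $(1+\tau Z)^p\le\exp(p\tau Z)\le1+p\tau Z+4p^2\tau^2$. Therefore the limit is
at most
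$$
1-p\tau\theta(2/\pi-1/4)<1-p\tau\theta/4\le(1-\theta\tau/4)^p .
$$
So it suffices to choose first $g$ and then $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} (ii)]
Starting from $u_0$, let $u_n$ be obtained from $u_{n-1}$ by Lemma \ref{lem3.2}
with $\tau_n=\theta/(16n)$, and set $R_n=R[u_n]$. Take an integer $p\ge1$. Since
$\sum\tau_n=\infty$, we have $\|R_n\|_{L_p}\to0$. Furthermore,
$$
\sum_{n\ge p}\|\cD(u_n-u_{n-1})\|_{L_p}
\le\frac8\theta\sum_{n\ge p}\big(\|R_{n-1}\|_{L_p}-\|R_n\|_{L_p}\big)<\infty .
$$
By H\"older's inequality both conclusions extend to all $p\in[1,\infty)$. The
functions $u_n$ converge uniformly and in $L_p$ to a continuous $u$ with
$u_0/2\le u\le3u_0/2$. Since $|L_1v|\le\cD v$, they also converge in
$H^\sigma_p$. Finally, $|\cD u-\cD u_n|\le\cD(u-u_n)\to0$ in $L_p$. Thus
$R[u]=\lim R_n=0$ in $L_p$.
\end{proof}

\section{Invariant measures of operators with lacunary coefficients}\label{sec4}

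We identify functions on $\bT^d=(\bR/2\pi\mathbb Z)^d$ with periodic functions on
$\bR^d$, and write $\mu(\phi)=\int\phi\,d\mu$. Let $a\in\bA_\theta$ be continuous
and periodic in $x$. A probability measure $\mu$ on $\bT^d$ is called
\emph{invariant} for $L_a$ if $\mu(L_aw)=0$ for all $w\in C^\infty(\bT^d)$.

\begin{lemma}\label{lem4.1}
Invariant measures exist. If $h\in C(\bT^d)$ and $\mu(h)>0$ for all of them, then
$L_aw+h>0$ for some $w\in C^\infty(\bT^d)$.
\end{lemma}

\begin{proof}
Suppose that the affine subspace $\{L_aw+h\}$ of $C(\bT^d)$ does not meet the open
cone of strictly positive functions. By the Hahn--Banach theorem there is a
probability measure $\mu$ with $\mu(L_aw+h)\le0$ for all $w$. It is invariant and
$\mu(h)\le0$. This proves the second assertion. For $h=0$ the supposition is true,
because $L_aw\le0$ at a maximum point of $w$. This proves the first one.
\end{proof}

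Set $\eta=1/100$. Let $q$ be a large integer, which will be fixed in Lemma
\ref{lem4.2}. Take a smooth radial function $\chi$ with values in $[0,1]$,
supported in $\{q^{-1/2}<|y|<q^{1/2}\}$ and equal to one for
$q^{-1/3}\le|y|\le q^{1/3}$. All our examples are dilations of functions of the
form
\begin{equation}\label{4.1}
a(x,y)=1-\sum_{k\ge1}\eps_km_k(x)e_k(x)\chi(q^ky),\qquad e_k(x)=\cos(q^kx_1),
\end{equation}
where $m_k\in C^\infty(\bT^d)$ and
\begin{equation}\label{4.2}
|m_k|\le1,\qquad0<\eps_k\le\min(\eta,\theta),\qquad
\eps_k/2\le\eps_{k+1}\le\eps_k .
\end{equation}
For each $y$ at most one term in \eqref{4.1} is different from zero. Hence $a$ is
regular and belongs to $\bA_\theta$.

For $\xi>0$ we have
\begin{equation}\label{4.3}
L_a\cos(\xi x_1)=-\xi^\sigma[a]_\xi\cos(\xi x_1),\qquad
[a]_\xi(x):=\int a(x,y/\xi)\,\nu(dy).
\end{equation}
In particular,
\begin{equation}\label{4.4}
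[a]_{q^k}=1-\sum_{j\ge1}\kappa_{j-k}\eps_jm_je_j,\qquad
\kappa_i:=\int\chi(q^iy)\,\nu(dy),\qquad\sum_i\kappa_i\le1.
\end{equation}
Since $\nu(|y|<r)\le Nr^{2-\sigma}$ and $\nu(|y|>r)\le Nr^{-\sigma}$, for large $q$
we have $1-\kappa_0+\sum_{i\ne0}2^{|i|}\kappa_i\le\eta$. As
$\eps_j\le2^{|j-k|}\eps_k$, this gives
\begin{equation}\label{4.5}
\big|[a]_{q^k}-1+\eps_km_ke_k\big|\le\eta\eps_k .
\end{equation}

The following weights serve as a substitute for conditioning on the first $k-1$
digits of $x_1$. For a function $\psi$ of one variable put
$|\psi|_2=\max_{i\le2}\sup|\psi^{(i)}|$, and let
$M_0=|\ln(\eta+\cos^2)|_2$, so that $M_0\ge1$. Denote by $\cW_k$ the set of
functions
$$
\phi(x)=\exp\sum_{1\le j<k}\psi_j(q^jx_1),\qquad
\psi_j\in C^\infty(\bT^1),\quad|\psi_j|_2\le\min(M_0,2^{k-j}\eps_k).
$$
Then $1\in\cW_k\subset\cW_{k+1}$, and for $\phi\in\cW_k$
\begin{equation}\label{4.6}
\phi\exp(\pm\eps_ke_k/12)\in\cW_{k+1},\qquad
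(\eta+e_k^2)\phi\in\cW_l\quad\text{if}\quad2^{l-k}\eps_l\ge M_0 .
\end{equation}

\begin{lemma}\label{lem4.2}
If $q=q(d,\sigma)$ is large enough, then for any $a$ given by
\eqref{4.1}--\eqref{4.2}, any invariant measure $\mu$ of $L_a$, any $k\ge1$, and
any $\phi\in\cW_k$,
\begin{equation}\label{4.7}
|\mu(e_k\phi)-\eps_k\mu(m_ke_k^2\phi)|\le2\eta\eps_k\mu(\phi),
\end{equation}
\begin{equation}\label{4.8}
\mu(e_k^2\phi)\ge(1/2-\eta)\mu(\phi).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $N$ depends only on $d$ and $\sigma$. Let $\psi=\ln\phi$,
$\xi\in\{q^k,2q^k\}$, and $e=\cos(\xi x_1)$. For large $q$,
$$
E:=\sum_{j<k}|\psi_j|_2\,q^{(j-k)\sigma/2}\le4q^{-\sigma/2}\eps_k\le1 .
$$
We have $|D\psi|\le E\xi$ and $|D^2\psi|\le E\xi^2$. By the second identity in
\eqref{3.2},
$$
|\delta_y(\phi e)-\phi\,\delta_ye|\le NE(\xi|y|)^2\phi\qquad\text{if }\xi|y|\le1.
$$
Now let $\xi|y|>1$. The quantity
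$$
|\psi(x+y)-\psi(x)|\le\sum_{j<k}|\psi_j|_2\min(2,q^{j-k}\xi|y|)
$$
is bounded both by $2E(\xi|y|)^{\sigma/2}$ and by $2M_0(1+\log_q(\xi|y|))$. We
take $q$ so large that $2M_0/\ln q\le\sigma/4$ and use the inequality
$|\exp t-1|\le|t|\exp|t|$. The first identity in \eqref{3.2} then yields
$$
|\delta_y(\phi e)-\phi\,\delta_ye|\le NE(\xi|y|)^{3\sigma/4}\phi
\qquad\text{if }\xi|y|>1.
$$
We integrate these two bounds against $aK$ and use \eqref{4.3}. For large $q$ we
get
$$
\big|\xi^{-\sigma}L_a(\phi e)+[a]_\xi\,e\phi\big|\le NE\phi\le\eta\eps_k\phi .
$$
Consequently $|\mu([a]_\xi\,e\phi)|\le\eta\eps_k\mu(\phi)$. For $\xi=q^k$ this and
\eqref{4.5} give \eqref{4.7}. For $\xi=2q^k$ we have $e=2e_k^2-1$ and
$|[a]_\xi-1|\le\eta$. Hence $|\mu(e\phi)|\le2\eta\mu(\phi)$, which gives
\eqref{4.8}.
\end{proof}

From now on $q$ is fixed. For a finite nonempty set $J$ of indices let
$$
\Sigma_J=\sum_{k\in J}\eps_ke_k,\qquad V_J=\sum_{k\in J}\eps_k^2 .
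$$
With respect to Lebesgue measure $\Sigma_J$ is typically of order $V_J^{1/2}$. The
next lemma gives a condition under which it is of order $V_J$ with respect to
$\mu$.

\begin{lemma}\label{lem4.3}
Let $s\in\{1,-1\}$, let $\mu$ be invariant for $L_a$, and assume that
\begin{equation}\label{4.9}
s\mu(m_ke_k^2\phi)\ge\mu(\phi)/5\qquad\text{for all }k\in J,\ \phi\in\cW_k .
\end{equation}
Then for any $\phi\in\cW_{\min J}$
$$
\mu\big(\phi\,I_{s\Sigma_J\le V_J/24}\big)\le\exp(-V_J/288)\,\mu(\phi).
$$
Condition \eqref{4.9} is satisfied if $m_k\equiv s$ for $k\in J$.
\end{lemma}

\begin{proof}
The last assertion follows from \eqref{4.8}. Let $k\in J$ and $\phi\in\cW_k$. By
\eqref{4.7} and \eqref{4.9} we have $s\mu(e_k\phi)\ge\eps_k\mu(\phi)/6$. Since
$\exp(-t)\le1-t+t^2$ for $|t|\le1$,
$$
\mu\big(\phi\exp(-s\eps_ke_k/12)\big)
\le\Big(1-\frac{\eps_k^2}{72}+\frac{\eps_k^2}{144}\Big)\mu(\phi)
\le\exp(-\eps_k^2/144)\mu(\phi).
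$$
Owing to \eqref{4.6}, we can apply this to the elements of $J$ one after another.
For $\phi\in\cW_{\min J}$ we obtain
$$
\mu\big(\phi\exp(-s\Sigma_J/12)\big)\le\exp(-V_J/144)\mu(\phi).
$$
Chebyshev's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm3} and of Theorem \ref{thm1} (i)}\label{sec5}

Let $\omega$ be a modulus violating \eqref{dini}. The numbers
$$
t_k=\min\big(\eta,\theta,\omega(q^{-k})/(8dq)\big)
$$
are positive and nonincreasing, and $\sum t_k^2=\infty$. Put $\eps_1=t_1$ and
$\eps_k=\max(t_k,\eps_{k-1}/2)$. Let $m_k\equiv1$ if $\eps_k=t_k$, and let
$m_k\equiv0$ otherwise. Then \eqref{4.2} holds. If $m_k=0$, then
$\eps_k=\eps_{k-1}/2$, so that
$$
\frac43\sum m_k\eps_k^2\ge\sum\eps_k^2=\infty.
$$
In this section $J=\{k\le n:m_k=1\}$ with $n\to\infty$. Thus $V_J\to\infty$.

Define $a$ by \eqref{4.1}. By the concavity of $\omega$,
$$
\omega_a(r)\le\sup_kt_k\min(2,q^kr)\le\frac{\omega(r)}{4d},\qquad
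|a(x,y)-1|\le\frac{\omega(|y|)}{4d}.
$$
Hence the function $a(4dx,4dy)$ satisfies the bounds required in Theorem
\ref{thm3}. In view of this dilation, it is enough to prove assertions (i) and
(ii) for $a$ itself, with $B_{4d}$ in place of $B_1$.

\begin{lemma}\label{lem5.1}
For any $g\in C_0^\infty$ there are $v_n\in C_0^\infty$ such that $v_n\to0$
uniformly and $(v_n,L_1v_n,L_av_n)\to(0,0,g)$ in $L_p$ for every
$p\in[1,\infty)$.
\end{lemma}

\begin{proof}
Set $w=V_J^{-1}\sum_{k\in J}\eps_kq^{-k\sigma}e_k$. Then $|w|\le N/V_J$ and
$L_1w=-\Sigma_J/V_J$. By \eqref{4.3} and \eqref{4.4},
\begin{multline*}
L_aw=L_1w+\frac1{2V_J}\sum_i\kappa_i\sum_\pm\\
\sum_{k\in J,\,k+i\ge1}\eps_k\eps_{k+i}m_{k+i}\cos\big(q^k(q^i\pm1)x_1\big).
\end{multline*}
The terms with $i=0$ and the minus sign add up to the constant $\kappa_0/2$. For
any other choice of $i$ and of the sign, the frequencies $q^k|q^i\pm1|$ are
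positive integers which grow at least by the factor $q$.

Recall that the $L_p(\bT^1)$-norm of $\sum c_k\cos(n_kt)$ is at most
$N(p)(\sum c_k^2)^{1/2}$ if the $n_k$ are positive integers with $n_{k+1}\ge2n_k$
(see Section V.8 of \cite{Zy}). Since $\sum\kappa_i\le1$, it follows that
$$
\|L_1w\|_{L_p(\bT^d)}+\|L_aw-\kappa_0/2\|_{L_p(\bT^d)}\le NV_J^{-1/2}.
$$
By Lemma \ref{lem3.1},
$$
|L_a(gw)-gL_aw|+|L_1(gw)-gL_1w|\le N\rho/V_J.
$$
Therefore the functions $2gw/\kappa_0$ have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The closure of the set in (i) is a linear space. By Lemma \ref{lem5.1} it contains
$\{0\}\times L_p$, and hence also $C_0^\infty\times L_p$. This proves (i).

Take $h\in C(\bT^d)$ with values in $[0,1]$ such that $h=1$ where
$\Sigma_J\ge V_J/24$ and $h=0$ where $\Sigma_J\le V_J/48$. The functions $e_k$ are
orthogonal, so that by Chebyshev's inequality
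$$
|B_{4d}\cap\{h>0\}|\le N/V_J\to0 .
$$
On the other hand, if $V_J$ is large, then Lemma \ref{lem4.3} with $\phi=1$ shows
that $\mu(h)>1/2$ for every invariant $\mu$. By Lemma \ref{lem4.1} there is a
smooth periodic $w$ such that $L_aw+h>1/2$. We may assume that $\max w=0$.

Fix $\zeta\in C_0^\infty(B_{4d})$, independent of $J$, such that $\cD\zeta\le1/4$
and $\zeta$ equals a constant $c_0>0$ on $[-\pi,\pi]^d$. For $u=w+\zeta$ we have
$L_au\ge-h$ and $u\le0$ outside $B_{4d}$. Also $\sup u\ge c_0$, because $w$
vanishes somewhere in $[-\pi,\pi]^d$. This proves (ii).
\end{proof}

Theorem \ref{thm1} (i) is the case $t\equiv\theta$, $\lambda=1$ of the following
lemma.

\begin{lemma}\label{lem5.2}
Let $\lambda>0$, let $t(y)$ be a bounded Borel function with
$t(y)\ge|a(x,y)-1|$ for all $x,y$, and let
$$
H[u]=L_1u+\int t(y)|\delta_yu|K(y)\,dy.
$$
Then there is $f\in\bigcap_{1\le p<\infty}L_p$ such that the equation
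$\lambda u-H[u]=f$ has no solution in any $H^\sigma_p$.
\end{lemma}

\begin{proof}
Take $\zeta_n\in C_0^\infty$ equal to $n+1$ on $B_1$. The function
$(\lambda-L_a)\zeta_n$ is continuous and bounded by a multiple of $\rho$.
Approximate it in $L_1\cap L_\infty$ by $g\in C_0^\infty$ and apply Lemma
\ref{lem5.1}. Adding the resulting function to $\zeta_n$, we find
$w_n\in C_0^\infty$ such that $w_n\ge n$ on $B_1$ and
$f_n:=|\lambda w_n-L_aw_n|$ satisfies $\|f_n\|_{L_p}\le2^{-n}$ for
$1\le p\le n$. The functions $f_n$ are uniformly continuous. Set $f=\sum f_n$.

Suppose that $u\in H^\sigma_p$ is a solution. Its mollifications $u^{(\eps)}$
belong to $C_b^\infty$ and vanish at infinity. Since $H$ is convex and translation
invariant, for fixed $n$ and small $\eps$ we have
$$
(\lambda-L_a)u^{(\eps)}\ge\lambda u^{(\eps)}-H[u^{(\eps)}]\ge f^{(\eps)}
\ge f_n-\lambda\ge(\lambda-L_a)(w_n-1).
$$
Hence $u^{(\eps)}-w_n+1$ cannot have a negative minimum. It follows that
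$u\ge n-1$ a.e.\ in $B_1$ for every $n$, which is impossible.
\end{proof}

\section{Proof of Theorem \ref{thm4} (ii)}\label{sec6}

\emph{Step 1. The coefficient.} Set
$$
\eps_k=\min(\eta,\theta,30k^{-1/2}),\qquad J_n=\{k:4^n\le k<2\cdot4^n\}.
$$
Fix $n_0$ so large that for all $n\ge n_0$ and $k\in J_n$
\begin{equation}\label{6.1}
\eps_k=30k^{-1/2},\qquad2^{4^{n+1}-k}\eps_{4^{n+1}}\ge M_0 .
\end{equation}
For $n\ge n_0$ we have $V_{J_n}\ge450$, and therefore
$\exp(-V_{J_n}/288)\le1/4$. Take a smooth odd function $\vartheta$ with values in
$[-1,1]$ which equals one on $[1,\infty)$. The function
$$
h_n=\vartheta\big(24\Sigma_{J_n}/V_{J_n}\big)
$$
plays the role of the majority in the block $J_n$. Define $a$ by \eqref{4.1}, where
$$
m_k=h_{n+1}\quad\text{if }k\in J_n,\ n\ge n_0,\qquad m_k=0\quad\text{otherwise}.
$$

For $k\in J_n$ the function $\eps_km_ke_k$ is bounded by $30\cdot2^{-n}$, and its
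Lipschitz constant is at most $Nq^{8\cdot4^n}$. Consider its increment over a
distance $r\le1/2$. If $r\ge q^{-16\cdot4^n}$, the increment is at most
$60\cdot2^{-n}\le N|\ln r|^{-1/2}$. Otherwise it is at most $Nr^{1/2}$. Thus
$\omega_a(r)\le N|\ln r|^{-1/2}$.

\emph{Step 2. Two approximations.} For $l>n_0$ and $s=\pm1$ define $a^{l,s}$ by
\eqref{4.1}, keeping the same $m_k$ for $k<4^l$ and taking $m_k\equiv s$ for
$k\in J_l$ and $m_k\equiv0$ for larger $k$. Then $|a^{l,s}-a|\le60\cdot2^{-l}$.
Let $\mu$ be an invariant measure of $L_{a^{l,s}}$. We claim that for
$n_0\le n\le l$
\begin{equation}\label{6.2}
s\mu(h_n\phi)\ge\mu(\phi)/2\qquad\text{for all }\phi\in\cW_{4^n}.
\end{equation}

We have $sh_n\ge1-2I_{s\Sigma_{J_n}\le V_{J_n}/24}$. Hence, by Lemma \ref{lem4.3},
inequality \eqref{6.2} follows from \eqref{4.9} with $J=J_n$. In particular, it
holds for $n=l$.

Suppose that \eqref{6.2} holds with $n+1$ in place of $n$, where $n_0\le n<l$.
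Take $k\in J_n$ and $\phi\in\cW_k$. By \eqref{4.6} and \eqref{6.1}, the function
$(\eta+e_k^2)\phi$ belongs to $\cW_{4^{n+1}}$. Using also \eqref{4.8}, we get
\begin{align*}
s\mu(m_ke_k^2\phi)&\ge s\mu\big(h_{n+1}(\eta+e_k^2)\ph\big)-\eta\mu(\phi)\\
&\ge\tfrac12\mu\big((\eta+e_k^2)\phi\big)-\eta\mu(\phi)
\ge(1/4-\eta)\mu(\phi).
\end{align*}
This implies \eqref{4.9} for $J_n$, and the claim follows by downward induction.
In particular, for $h:=h_{n_0}$ we have $s\mu(h)\ge1/2$, no matter how large $l$
is.

\emph{Step 3. Two solutions.} The operator $L_{a^{l,s}}-L_1$ is bounded in each of
the spaces $C^j(\bT^d)$. By the Fredholm alternative and the maximum principle, for
any $\lambda>0$ there is $u=u^{l,s}\in C^\infty(\bT^d)$ such that
$$
\lambda u-L_{a^{l,s}}u=\lambda h.
$$
Moreover, $|u|\le1$, $|L_{a^{l,s}}u|\le2\lambda$, and $\mu(u)=\mu(h)$.

Let $\bar u$ be the mean value of $u$. At a maximum point of $u$ we have
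$\delta_yu\le0$ for all $y$. Keeping only $y\in[-\pi,\pi]^d$ in the integral which
defines $L_{a^{l,s}}u$, we find that $\max u-\bar u\le N(d,\sigma)\lambda$. In the
same way $\bar u-\min u\le N(d,\sigma)\lambda$. Fix $\lambda$, independent of $l$
and $s$, so that the oscillation of $u$ is at most $1/4$. Then
\begin{equation}\label{6.3}
su^{l,s}\ge1/4\quad\text{in }\bR^d .
\end{equation}

By Theorem 12.1 of \cite{CS09}, if $b\in\bA_\theta$, $u$ is smooth, and
$|u|+|L_bu|\le1$ in $\bR^d$, then the $C^\alpha$-norm of $u$ is at most $N$, where
$\alpha>0$ and $N$ depend only on $d,\sigma,\theta$. Hence, along a subsequence,
$u^{l,\pm1}$ converge uniformly to H\"older continuous functions $u^\pm$. Since
$a^{l,\pm1}\to a$ uniformly, both $u^+$ and $u^-$ are viscosity solutions of
$\lambda u-L_au=\lambda h$. By \eqref{6.3} we have $\pm u^\pm\ge1/4$.

For a solution of the martingale problem for $L_{a^{l,s}}$ starting at $x$,
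$$
\mathbb E\int_0^\infty\lambda e^{-\lambda t}h(X_t)\,dt=u^{l,s}(x).
$$
The integral is a bounded continuous functional on the Skorokhod space. Passing to
weak limits as $l\to\infty$, we obtain two solutions for $L_a$ which give this
functional expectations of opposite signs. Finally, a dilation turns $\lambda$
into $1$. \qed

\section{A priori estimates}\label{sec7}

In this section $p\in(1,\infty)$, $\lambda\ge1$, $a\in\bA_\theta$, and
$\omega_a\le\omega$, where $\omega$ is a modulus. The constants $N$ depend only on
$d,\sigma,\theta$, and $p$.

Take a smooth radial $\varphi$ equal to one on $B_1$ and supported in $B_2$. Let
$S_k$ be the Fourier multiplier $\varphi(2^{-k}\xi)$. Set $\Delta_0=S_0$,
$\Delta_k=S_k-S_{k-1}$ for $k\ge1$, and $u_k=\Delta_ku$. By the spectrum of a
function we mean the support of its Fourier transform. Let $a_k=S_{k-4}a$, where
the operator acts in $x$. By the concavity of $\omega$,
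$$
|a-a_k|\le\omega_k:=N\omega(2^{-k}).
$$
Also put $\gamma_k=\sup_{t\ge1}t^{-\sigma/4}\omega(2^{-k}t)$. Then $\gamma_k\to0$
and
\begin{equation}\label{7.1}
\omega(2^{-k})+\omega(|x|)\le2\gamma_k\la2^kx\ra^{\sigma/4}.
\end{equation}

Lemma \ref{lemA} in the Appendix provides kernels $\Phi_k\ge0$ with spectra in
$\bar B_{2^k}$ such that
\begin{equation}\label{7.2}
\cD u_k\le2^{k\sigma}\Phi_k*|u_k|\le N2^{k\sigma}\bM u_k .
\end{equation}
Introduce
$$
\sT u=\sum_{k\ge0}L_{a_k}u_k,\qquad\sR u=\sum_{k\ge0}L_{a-a_k}u_k,\qquad
\sQ u=\sum_{k\ge0}\omega_k2^{k\sigma}\Phi_k*|u_k| .
$$

We use three norms on sequences of functions $F=(F_k)_{k\ge0}$:
$$
\|F\|_{(1)}=\Big\|\Big(\sum_k|F_k|^2\Big)^{1/2}\Big\|_{L_p},\qquad
\|F\|_{(2)}=\sum_{n\ge0}2^{n/4}
\Big\|\Big(\sum_{k\in\Lambda_n}|F_k|^2\Big)^{1/2}\Big\|_{L_p},
$$
$$
\|F\|_{(3)}=\sup_k8^k\|F_k\|_{L_\infty},
$$
where $\Lambda_n=\{k:2^n\le k+1<2^{n+1}\}$. Shifts of the index are bounded in each
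of these norms. So is the map $(F_k)\mapsto(\bM F_k)$, by the Fefferman--Stein
vector-valued maximal inequality \cite{St}. Let $X_i$ and $Y_i$ be the Banach
spaces of tempered distributions with finite norms
$$
\|f\|_{X_i}=\|(\Delta_kf)\|_{(i)},\qquad
\|u\|_{Y_i}=\|((\lambda+2^{k\sigma})u_k)\|_{(i)} .
$$
By the Littlewood--Paley theorem $X_1=L_p$ and $Y_1=H^\sigma_p$, and $\|u\|_{Y_1}$
is equivalent to $\lambda\|u\|_{L_p}+\|u\|_{H^\sigma_p}$ uniformly in $\lambda$.
Moreover, $X_2\subset X_1$, $Y_2\subset Y_1$, and $Y_3\subset C^2_b$. By
\eqref{7.2},
\begin{equation}\label{7.3}
L_au=\sT u+\sR u,\qquad|\sR u|\le\sQ u\qquad\text{for }u\in Y_3 .
\end{equation}

\begin{lemma}\label{lem7.1}
There is $\lambda_0=\lambda_0(d,\sigma,\theta,p,\omega)$ such that, for
$\lambda\ge\lambda_0$ and $i=1,2,3$, the operator $\lambda-\sT$ is an isomorphism
of $Y_i$ onto $X_i$ and of $Y_i\cap Y_3$ onto $X_i\cap X_3$. Furthermore,
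$\|u\|_{Y_i}\le N\|(\lambda-\sT)u\|_{X_i}$.
\end{lemma}

\begin{proof}
For each $y$ the function $a_j(\cdot,y)$ has spectrum in $\bar B_{2^{j-3}}$. Hence
$\Delta_kL_{a_j}u_j=0$ if $|j-k|>2$. Together with \eqref{7.2} this shows that
$\sT:Y_i\to X_i$ is bounded.

Let $u\in Y_i$ and $f=(\lambda-\sT)u$. Fix $k$ and $z\in\bR^d$, and put
$b(y)=a(z,y)$. Then
$$
(\lambda-L_b)u_k=\Delta_kf+\Delta_k\sum_{|j-k|\le2}L_{a_j-b}u_j .
$$
By \eqref{7.1} and \eqref{7.2}, for $|j-k|\le2$,
$$
|L_{a_j-b}u_j(x)|\le N\gamma_k\la2^k(x-z)\ra^{\sigma/4}2^{j\sigma}\bM u_j(x).
$$
We convolve the equation with the kernel $\Gamma$ from Lemma \ref{lemB} and
evaluate the result at $z$. Both $\Gamma$ and $\Delta_k\Gamma$ are bounded by
$N2^{kd}\la2^kx\ra^{-d-\sigma/2}$. Therefore
$$
(\lambda+2^{k\sigma})|u_k(z)|\le N\bM(\Delta_kf)(z)
+N\gamma_k\sum_{|j-k|\le2}2^{j\sigma}\bM\bM u_j(z).
$$
Set $\beta_k=2^{k\sigma}/(\lambda+2^{k\sigma})$. Taking norms, we obtain
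$$
\|u\|_{Y_i}\le N\|f\|_{X_i}+N\sup_k(\gamma_k\beta_k)\|u\|_{Y_i}.
$$
The supremum tends to zero as $\lambda\to\infty$, and the a priori estimate
follows.

The same estimate holds for $1+t(a-1)$, $t\in[0,1]$, in place of $a$. For $t=0$ we
have $\sT=L_1$. By Lemma \ref{lemB}, the function $u=(\lambda-L_1)^{-1}f$ satisfies
$(\lambda+2^{k\sigma})|u_k|\le N\bM(\Delta_kf)$, so that $\lambda-L_1$ is onto. The
method of continuity now applies in each of the spaces in question.
\end{proof}

\begin{lemma}\label{lem7.2}
Suppose that either $i=1$ and \eqref{dini} holds, or $i=2$ and
$\omega(r)=o(|\ln r|^{-1/2})$. Then the Lipschitz constants of the maps
$$
\sR:Y_i\to X_i,\qquad\sQ:Y_i\to X_i,\qquad\sQ:Y_3\to X_3
$$
tend to zero as $\lambda\to\infty$, at a rate depending only on
$d,\sigma,\theta,p,\omega$. In the first case the same is true of
$\|\cD_\omega u\|_{L_p}/\|u\|_{Y_1}$, uniformly in $u\ne0$.
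\end{lemma}

\begin{proof}
Let $\beta_k$ be as above and $U_k=(\lambda+2^{k\sigma})\bM u_k$. Denote by $F$
either $\sR u$ or $\sQ(v+u)-\sQ v$. The $k$th term of the series for $F$ is bounded
by $N\omega_k\beta_kU_k$.

In the case of $\sQ$ the $k$th term has spectrum in $\bar B_{2^k}$, so that only
$k\ge l-1$ contribute to $\Delta_lF$. Hence
$\|F\|_{X_3}\le N\sup_k(\omega_k\beta_k)\|u\|_{Y_3}$, which proves the assertion
about $Y_3$.

Let $i=1$. By the Cauchy--Schwarz inequality
$$
\|F\|_{L_p}\le N\Big(\sum_k\omega_k^2\beta_k^2\Big)^{1/2}\|u\|_{Y_1},
$$
and the sum tends to zero by \eqref{dini} and dominated convergence. By
\eqref{7.1} and Lemma \ref{lemA} we have $\cD_\omega u_k\le N\gamma_k\beta_kU_k$.
The sequence $\gamma_k\le\sum_{j\ge0}2^{-j\sigma/4}\omega(2^{j+1-k})$ is square
summable by \eqref{dini}. So the same argument applies to
$\cD_\omega u\le\sum_k\cD_\omega u_k$.

Let $i=2$. Denote by $F^n$ the sum of the terms of $F$ with $k\in\Lambda_n$, and
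set
$$
\alpha_n=2^{n/2}\omega\big(2^{-2^{n-1}}\big),\qquad
Z_n=\Big\|\Big(\sum_{k\in\Lambda_n}U_k^2\Big)^{1/2}\Big\|_{L_p},\qquad
\bar\beta_n=\max_{k\in\Lambda_n}\beta_k .
$$
By assumption $\alpha_n\to0$. Let $C_{mn}$ be the $L_p$-norm of
$(\sum_{l\in\Lambda_m}|\Delta_lF^n|^2)^{1/2}$. The set $\Lambda_n$ has $2^n$
elements. Hence the Littlewood--Paley and Cauchy--Schwarz inequalities give
$$
C_{mn}\le N\|F^n\|_{L_p}\le N\alpha_n\bar\beta_nZ_n .
$$
We use this bound for $m\le n+2$.

Let $m\ge n+3$. In the case of $\sQ$ we have $C_{mn}=0$. In the case of $\sR$, put
$j=2^{m-1}$. For $k\in\Lambda_n$ the spectrum of $L_{a_j-a_k}u_k$ lies in
$B_{2^j}$, so this function is annihilated by $\Delta_l$ for $l\in\Lambda_m$.
Therefore, in computing $C_{mn}$ we may replace $a-a_k$ with $a-a_j$, and
$$
C_{mn}\le N\omega_j2^{n/2}\bar\beta_nZ_n
\le N2^{(n-m)/2}\alpha_m\bar\beta_nZ_n .
$$
Summing up, we get
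$$
\|F\|_{X_2}\le\sum_{m,n}2^{m/4}C_{mn}
\le N\sup_n\Big(\bar\beta_n\sup_{m\ge n}\alpha_m\Big)\sum_n2^{n/4}Z_n .
$$
The last sum is at most $N\|u\|_{Y_2}$, and the factor in front of it tends to zero
as $\lambda\to\infty$.
\end{proof}

Since the Alexandrov estimate is not available a priori, solvability in $Y_i$ does
not by itself give information on generalized solutions. The next lemma fills this
gap by providing classical supersolutions.

\begin{lemma}\label{lem7.3}
Under the assumptions of Lemma \ref{lem7.2}, let $p>d/\sigma$ and let $\lambda$ be
large enough. Then for any $f\in X_i\cap X_3$ there is $v\in C^2_b$ such that
$$
\lambda v-L_av\ge f\quad\text{in }\bR^d,\qquad\sup|v|\le N\|f\|_{X_i}.
$$
\end{lemma}

\begin{proof}
By Lemmas \ref{lem7.1} and \ref{lem7.2}, the map
$v\mapsto(\lambda-\sT)^{-1}(f+\sQ v)$ acts in $Y_i\cap Y_3$ and has Lipschitz
constant at most $1/2$ in each of the two norms. Its fixed point satisfies
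$\|v\|_{Y_i}\le N\|f\|_{X_i}$. The embedding $H^\sigma_p\subset C_b$ gives the bound
for $\sup|v|$. By \eqref{7.3}, $\lambda v-L_av=f+\sQ v-\sR v\ge f$.
\end{proof}

\section{Proof of Theorem \ref{thm2} and of Theorem \ref{thm4} (i)}\label{sec8}

\begin{proof}[Proof of Theorem \ref{thm2}]
The operator $\sT+\sR$ is bounded from $H^\sigma_p$ to $L_p$ and coincides with
$L_a$ on the Schwartz space. The equation in (i) is equivalent to
$$
u=(\lambda-\sT)^{-1}\big(f+\sR u+G[u]\big).
$$
By Lemmas \ref{lem7.1} and \ref{lem7.2}, for large $\lambda$ the right-hand side has
Lipschitz constant at most $1/2$ in $Y_1$. This proves (i).

To prove (ii), fix $\lambda$ as in Lemma \ref{lem7.3}. The function $(L_au)_-$ is
continuous. Take $f\in C_0^\infty$ such that $f\ge(L_au)_-$ in $B_1$ and
$\|f\|_{L_p}\le\|(L_au)_-\|_{L_p(B_1)}+\eps$. Let $v$ be the function from Lemma
\ref{lem7.3}, and put $M=\sup|v|$, $w=u-v$. Then $L_aw\ge-\lambda M$ in $B_1$ and
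$w\le M$ outside $B_1$.

If $\sup w>M$, the supremum is attained at a point of $B_1$. Keeping only $|y|>2$
in the integral, we see that $L_aw\le-c_1(\sup w-M)$ at this point, where
$c_1=c_1(d,\sigma,\theta)>0$. In any case $\sup u\le(2+\lambda/c_1)M$. It remains
to let $\eps\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4} (i)]
The function $\omega_a$ is subadditive. Hence its least concave majorant $\omega$
is at most $2\omega_a$, and the results of Section \ref{sec7} apply with $i=2$. Fix
$p>\max(1,d/\sigma)$. Take $\lambda_0\ge1$ so large that, for
$\lambda\ge\lambda_0$, Lemma \ref{lem7.3} holds and
$\lambda-\sT-\sR:Y_2\to X_2$ is an isomorphism.

We claim that for $\lambda\ge\lambda_0$, $f\in C_0^\infty$, and $\eps>0$ there are
$\phi_\pm\in C^2_b$ such that
\begin{equation}\label{8.1}
(\lambda-L_a)\phi_-\le f\le(\lambda-L_a)\phi_+,\qquad\phi_+-\phi_-\le N\eps .
\end{equation}
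Let $u=(\lambda-\sT-\sR)^{-1}f$. We have $S_nu\in Y_3$ and $S_nu\to u$ in $Y_2$.
Hence, for some $n$, the function $g=f-(\lambda-L_a)S_nu$ satisfies
$\|g\|_{X_2}\le\eps$. It is bounded and uniformly continuous, so that
$|g-S_lg|\le\eps$ for some $l$. Moreover, $S_lg\in X_3$ and
$\|S_lg\|_{X_2}\le N\eps$. Let $v_\pm$ be the functions given by Lemma
\ref{lem7.3} for $\pm S_lg$. Then $\phi_\pm=S_nu\pm(v_\pm+\eps)$ satisfy
\eqref{8.1}.

For any solution of the martingale problem, \eqref{8.1} implies that
$$
\mathbb E\phi_-(X_0)\le\int_0^\infty e^{-\lambda t}\,\mathbb Ef(X_t)\,dt
\le\mathbb E\phi_+(X_0).
$$
As $\eps$ is arbitrary, the integral is determined by the law of $X_0$, for all
$f\in C_0^\infty$ and $\lambda\ge\lambda_0$. By the uniqueness of Laplace
transforms and the right continuity of paths, the law of each $X_t$ is determined
as well. This proves the assertion about the martingale problem.

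Next, let $\lambda\ge\lambda_0$, and let $u^1,u^2$ be viscosity solutions with
bounded continuous right-hand sides $f^1,f^2$. For
$\Psi(x)=\la x/r\ra^{\sigma/2}$ we have $\cD\Psi\le Nr^{-\sigma}$. Fix $r$ so that
$(\lambda-L_a)\Psi\ge\Psi/2$. Since $\Psi$ tends to infinity at infinity, there is
$f\in C_0^\infty$ with $|f-f^1|\le\eps\Psi/2$. Take $\phi_\pm$ from \eqref{8.1}.
The function $u^1-\phi_+-\eps\Psi$ attains its maximum, and $u^2-\phi_-+\eps\Psi$
attains its minimum. The definition of viscosity solutions at these points yields
$$
u^1\le\phi_++\eps\Psi,\qquad
u^2\ge\phi_--\eps\Psi-\lambda^{-1}\sup(f^1-f^2).
$$
Letting $\eps\downarrow0$, we obtain
\begin{equation}\label{8.2}
\lambda\sup(u^1-u^2)\le\sup(f^1-f^2).
\end{equation}
This proves uniqueness for $\lambda\ge\lambda_0$. If $0<\lambda<\lambda_0$ and
$u^1,u^2$ solve $\lambda u-L_au=f$, apply \eqref{8.2} with $\lambda_0$ in place of
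$\lambda$ and with $f^j=f+(\lambda_0-\lambda)u^j$. This gives
$\lambda\sup(u^1-u^2)\le0$, and by symmetry $u^1=u^2$.
\end{proof}

\section{Appendix}

Here we prove the two kernel estimates used in Section \ref{sec7}.

\begin{lemma}\label{lemA}
There is a function $\Phi\ge0$ with spectrum in $\bar B_1$ such that, with
$\Phi_k(x)=2^{kd}\Phi(2^kx)$, for any $k\ge0$ and any bounded $v$ with spectrum in
$\bar B_{2^{k+1}}$,
$$
\int\la2^ky\ra^{\sigma/2}|\delta_yv|K(y)\,dy\le2^{k\sigma}\Phi_k*|v|
\le N2^{k\sigma}\bM v .
$$
\end{lemma}

\begin{proof}
After a dilation we may assume that $k=0$. Then $v=v*g$ with a fixed Schwartz
function $g$. So the left-hand side is at most the convolution of $|v|$ with
$$
\int\la y\ra^{\sigma/2}|\delta_yg(x)|K(y)\,dy\le N\la x\ra^{-d-\sigma/2}.
$$
Let $g_1\ne0$ be a Schwartz function with spectrum in $B_{1/2}$. The function
$\la\cdot\ra^{-d-\sigma/2}*|g_1|^2$ has spectrum in $\bar B_1$ and is comparable to
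$\la\cdot\ra^{-d-\sigma/2}$. A suitable multiple of it can be taken as $\Phi$. The
second inequality holds because $\Phi$ has an integrable radially decreasing
majorant.
\end{proof}

\begin{lemma}\label{lemB}
Let $b\in\bA_\theta$ be independent of $x$, $\lambda\ge1$, and $k\ge0$. Then there
is a function $\Gamma$ such that
$$
|\Gamma(x)|\le N(d,\sigma,\theta)2^{kd}\la2^kx\ra^{-d-\sigma/2},\qquad
(\lambda+2^{k\sigma})u_k=\Gamma*(\lambda-L_b)u_k
$$
whenever $u_k=\Delta_ku$ is bounded.
\end{lemma}

\begin{proof}
The dilation by $2^k$ preserves $\bA_\theta$ and replaces $\lambda$ with
$\lambda'=2^{-k\sigma}\lambda$. After it the spectrum of $u_k$ lies in
$\{1/2\le|\xi|\le2\}$ if $k\ge1$, and in $\bar B_2$ if $k=0$. In each of these two
cases fix $g$ such that $\hat g\in C_0^\infty$ equals one near the set in question.
In the first case we also require that $\hat g$ vanish near the origin. The symbol
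$m$ of $-L_b$ satisfies $m(\xi)\ge(1-\theta)|\xi|^\sigma$. Hence in both cases
$\lambda'+m\ge c_2(\lambda'+1)$ on the support of $\hat g$, where
$c_2=c_2(d,\sigma,\theta)>0$.

Let $g_t$ be the image of $g$ under the convolution semigroup of probability
measures generated by $L_b$. Set
$$
\Gamma=(\lambda'+1)\int_0^\infty e^{-\lambda't}g_t\,dt .
$$
Then $\hat\Gamma=(\lambda'+1)\hat g/(\lambda'+m)$, which gives the required
identity. By Fourier inversion
$$
e^{-\lambda't}|g_t|\le Ne^{-c_2(\lambda'+1)t}.
$$
Given $\eps>0$, by \eqref{3.1} there is $r$ such that $L_b\rho_r\le\eps\rho_r$.
Since $|g|\le N\rho_r$, the maximum principle gives
$$
e^{-\lambda't}|g_t(x)|\le N_\eps e^{\eps t}\la x\ra^{-d-\sigma}.
$$
Raise these two estimates to the powers $s=\sigma/(2d+2\sigma)$ and $1-s$,
respectively, and multiply them. With $\eps=c_2s/2$ we get
$$
e^{-\lambda't}|g_t(x)|\le Ne^{-c_2s(\lambda'+1)t/2}\la x\ra^{-d-\sigma/2}.
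$$
Integration in $t$ finishes the proof.
\end{proof}

\end{document}
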